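# Genealogy for branching random walk in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Particles perform random walks on $\mathbb Z^d$ and split at rates given by an i.i.d. random potential. We determine the family tree of a uniform sample from the population at a large time. For every unbounded potential with slowly varying quantiles, including all Weibull, double-exponential and lighter tails, it converges to the Bolthausen–Sznitman coalescent under an explicit deterministic time change. For Pareto-type potentials the same coalescent appears, with a random clock read off a geodesic of the lilypad model. For bounded potentials, by contrast, the times at which sampled lineages split are tight. As applications, we show that in the unbounded case family sizes are Poisson–Dirichlet and the population has stable fluctuations. The proofs rest on a Ghirlanda–Guerra identity, which we derive from Kolmogorov's forward and backward equations.

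## 1. Introduction and main results

### 1.1. Introduction

Let $(\xi(z),z\in\mathbb Z^d)$ be i.i.d. nonnegative random variables, called the potential. At time zero there is one particle, at the origin. Every particle jumps to each neighbouring site at rate one, and while at $z$ it splits in two at rate $\xi(z)$. Given the potential, particles behave independently. This branching random walk (BRW) goes back to Gärtner and Molchanov [15]. It can be read as a population that mutates and reproduces in a random fitness landscape.

The expected number $u(z,t)$ of particles at $z$ at time $t$, given $\xi$, solves the parabolic Anderson model (PAM)
$$\partial_tu=\Delta u+\xi u,\qquad u(\cdot,0)=\mathbf 1_{\{0\}}.$$
Most of the literature concerns $u$; see the survey [20]. The particles themselves were studied for Pareto potentials by Ortgiese and Roberts [22–24]. They found the growth rate at every site in terms of a deterministic function of the potential, the lilypad model, and proved that one site carries almost the whole population. In [22, Section 1.3] they left open the description of the genealogy.

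The genealogy cannot be read from growth rates. It depends on the ratios of family sizes up to factors $1+o(1)$, while growth rates give only the leading order of their logarithms. Nor is it visible in the PAM, since it is created by the randomness that the PAM averages out.

In this article we solve the problem for Pareto potentials and for the standard classes of lighter tails. The answer is the same for all the unbounded ones: the genealogy is the Bolthausen–Sznitman coalescent, and the law of the potential affects only its clock.

### 1.2. Main results

We write $\operatorname{Prob}$ for the law of the potential, $P^\xi$ for the law of the BRW given $\xi$, and $\mathbb P$ for the joint law. The set of particles alive at time $t$ is $Y(t)$, their number is $N(t)$, and $N(z,t)$ of them are at $z$. The natural filtration is $(\mathcal F_s)$. Throughout, $|\cdot|$ is the $\ell^1$-norm.

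We suppose that $\xi(0)$ is not almost surely zero, and let
$$Q(R)=\inf\{x\ge0:\operatorname{Prob}(\xi(0)>x)\le R^{-d}\}.$$
This is the typical height of the potential's maximum within distance $R$. Our only further assumption is that for some $\kappa\in[0,1)$,
$$\lim_{R\to\infty}Q(xR)/Q(R)=x^\kappa\qquad\text{for all }x>0. \tag{1.1}$$
Then $\xi(0)$ has a finite moment of some order larger than $d$, so $U(t)=E^\xi[N(t)]$ is almost surely finite [15]. There are three cases.

* *Light tails*: $\xi(0)$ is unbounded and $\kappa=0$. This includes every unbounded law in the Gumbel domain of attraction, such as the lognormal, Weibull and double-exponential laws. It also includes lattice laws such as the geometric and Poisson laws.
* *Heavy tails*: $\kappa>0$. Equivalently, the tail of $\xi(0)$ is regularly varying with index $-\alpha$, where $\alpha=d/\kappa>d$. This includes the Pareto potentials of [22].
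* *Bounded potentials*. Here (1.1) holds automatically.

In the unbounded cases we fix a continuous, strictly increasing, regularly varying function $a$ with $a(0)=0$ such that
$$a(t)\sim Q(r(t)),\qquad\text{where } r(t)=\frac{t\,a(t)}{\log a(t)}. \tag{1.2}$$
To obtain one, compose $Q$ with an asymptotic inverse of $R\log Q(R)/Q(R)$ and smooth the result; see [3, Theorem 1.5.12]. The index of $a$ is $\kappa/(1-\kappa)$. By time $t$, particles travel distances of order $r(t)$ and find potential values of order $a(t)$.

At time $t$, choose particles $V_1,V_2,\dots$ independently and uniformly from $Y(t)$. We include this choice in $P^\xi$ and $\mathbb P$. For $s\le t$, let $\Pi_n(s)$ be the partition of $[n]=\{1,\dots,n\}$ in which $i$ and $j$ share a block when $V_i$ and $V_j$ have the same ancestor at time $s$. Let $T_{ij}$ be the time at which their ancestral lines split, with $T_{ij}=\infty$ if $V_i=V_j$.

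The *Bolthausen–Sznitman coalescent* [5] is the Markov process on partitions of $[n]$, started from singletons, in which any $k\ge 2$ of the $b$ current blocks merge at rate $(k-2)!(b-k)!/(b-1)!$. For $\beta\in(0,1]$ we write $\Gamma_n(\beta)$ for its state at time $\log(1/\beta)$. Two given integers lie in different blocks of $\Gamma_n(\beta)$ with probability $\beta$.

Given $s_1<\dots<s_m$ and $\beta_1\le\dots\le\beta_m$, which may depend on $t$ and $\xi$, we write
$$(\Pi(s_j))_{j\le m}\approx(\Gamma(\beta_j))_{j\le m}$$
if the following holds for every $n$. The total variation distance between the $P^\xi$-law of $(\Pi_n(s_j))_{j\le m}$ and the law of $(\Gamma_n(\beta_j))_{j\le m}$ tends to zero in probability as $t\to\infty$.

**Theorem 1.1 (Light tails).** *Suppose that the potential has light tails. Fix $0<\beta_1<\dots<\beta_m<1$ and define $s_j$ by $a(s_j)=\beta_ja(t)$. Then*
$$(\Pi(s_j))_{j\le m}\approx(\Gamma(\beta_j))_{j\le m}.$$
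*In particular, $a(T_{12})/a(t)$ converges in law to a uniform random variable $\mathsf U$ on $[0,1]$.*

For the Weibull tail $\exp(-x^\gamma)$ we have $a(t)\sim(d\log t)^{1/\gamma}$, so $\log T_{12}/\log t\Rightarrow \mathsf U^\gamma$. For the double-exponential tail $\exp(-e^{x/\varrho})$ we get $\log\log T_{12}/\log\log t\Rightarrow\mathsf U$. Neither limit depends on $d$.

For heavy tails the clock depends on the environment. Put $\xi_t(z)=(\xi(z)\vee1)/a(t)$. A *route* is a finite sequence of sites $0=y_0,y_1,\dots,y_k$. Its *arrival times* and its *value* are
$$h_j=\sum_{i=1}^j\frac{|y_i-y_{i-1}|}{r(t)\,\xi_t(y_{i-1})},\qquad \Phi=\xi_t(y_k)(1-h_k).$$
We call $h_k$ its *duration*.

If a route has positive value, deleting the sites that are not strict records of $\xi_t$ cannot decrease that value. Also $\xi(z)=o(|z|)$ almost surely, so the routes of duration at most one stay in a finite set. Hence the maximal value $\Phi^*$ is attained by a route along which $\xi_t$ strictly increases. We fix one such route and call it the *optimal route*. Along it we set
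$$\beta_t(\sigma)=\frac{\xi_t(y_j)}{\xi_t(y_k)}\qquad\text{for } h_j\le\sigma<h_{j+1},$$
where $h_{k+1}=\infty$. For Pareto potentials, up to normalization and asymptotically equivalent scales, the optimal route is the geodesic to the maximizer in the lilypad model of [22].

**Theorem 1.2 (Heavy tails).** *Suppose that the potential has heavy tails. For any $0<\sigma_1<\dots<\sigma_m<1$,*
$$(\Pi(\sigma_jt))_{j\le m}\approx(\Gamma(\beta_t(\sigma_j)))_{j\le m}.$$

When the potential is bounded, sampled lineages separate at the very beginning.

**Theorem 1.3 (Bounded potentials).** *If the potential is bounded, then almost surely*
$$\lim_{s\to\infty}\ \sup_{t\ge s}P^\xi(T_{12}>s)=0.$$

### 1.3. Applications to family sizes and fluctuations

For $\beta\in(0,1)$, let $\mathrm{PD}(\beta,0)$ be the Poisson–Dirichlet law [27]. It is the law of the sequence $(e_k^{-1/\beta}/\sum_je_j^{-1/\beta})_{k\ge1}$, where $e_1<e_2<\cdots$ are the points of a unit Poisson process on $(0,\infty)$. Let $\mathrm{PD}(1,0)$ be the law of the zero sequence. For $v\in Y(s)$, write $N_v(t)$ for the number of descendants of $v$ at time $t$.

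**Theorem 1.4.** *For light tails, fix $\beta\in(0,1)$ and define $s$ by $a(s)=\beta a(t)$. For heavy tails, fix $\sigma\in(0,1)$ and let $s=\sigma t$ and $\beta=\beta_t(\sigma)$. The following limits hold in $\mathbb P$-probability as $t\to\infty$.*

*(i) For each $k$, consider the law, given $\xi$ and $\mathcal F_s$, of the $k$ largest proportions $N_v(t)/N(t)$, $v\in Y(s)$. Its Lévy–Prokhorov distance from the law of the first $k$ terms of $\mathrm{PD}(\beta,0)$ tends to zero.*

*(ii) Define $\mu_t$ by $E^\xi[e^{-N(t)/\mu_t}\mid\mathcal F_s]=e^{-1}$. Then for every $\theta>0$,*
$$E^\xi\big[e^{-\theta N(t)/\mu_t}\mid\mathcal F_s\big]-e^{-\theta^\beta}\to0.$$

So when $\beta<1$ there is no law of large numbers, although the population at time $s$ is enormous. Given everything up to time $s$, the population at time $t$ is still a stable random variable of index $\beta$. For light tails the index is $a(s)/a(t)$. The laws in (ii) are the transition laws of Neveu's continuous-state branching process [2].

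### 1.4. The parabolic Anderson model revisited

In a constant environment, $N(t)/U(t)$ converges to a positive limit. For the unbounded potentials considered here, neither the PAM nor any other function of the environment predicts $N(t)$ up to a constant factor.

**Theorem 1.5.** *(i) If the potential is unbounded, then for every $K>1$,*
$$\sup_{c>0}P^\xi\big(c\le N(t)\le Kc\big)\to0\qquad\text{in probability.}$$
*In particular, $N(t)/U(t)\to0$ in $\mathbb P$-probability.*

*(ii) If the potential is bounded, then almost surely the variables $\log N(t)$, $t\ge0$, centred at their $P^\xi$-medians, are tight under $P^\xi$.*

### 1.5. Related work

Localization of the PAM was proved for Pareto potentials in [21], for Weibull potentials in [14] and for double-exponential potentials in [4]. For the BRW, the closest results are those of Ortgiese and Roberts: the lilypad approximation [22], one-point localization [23], and a scaling limit with ageing [24]. The lilypad model is theirs, and so is the strategy of passing large groups of particles between ever better sites. Our Lemmas 2.2, 2.3, 4.2, 6.1 and 6.2 adapt their arguments.

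For bounded environments, Comets and Popov [10] showed in discrete time that the actual and expected particle numbers have the same local growth rates. Our Lemma 7.1 is a continuous-time version of their lower bound. Other work concerns the maximal particle [8], and survival and Yaglom limits [9]. To our knowledge, the genealogy of the present model has not been described before for any nonconstant potential.

For single-type Galton–Watson processes, genealogies of uniform samples are described in [18]. Brunet, Derrida, Mueller and Munier [7] predicted the Bolthausen–Sznitman coalescent for populations under selection. It has been obtained for branching Brownian motion with absorption [1] and for a Moran model with beneficial mutations [28]. Stable laws whose index is a ratio of growth rates appear in the tumour models of [12, 13], and their link with this coalescent is pointed out in [28, Section 3.4]. Those models have no quenched spatial disorder.

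The Ghirlanda–Guerra identities come from spin glasses [16]. It is well known that, together with ultrametricity, they characterize Ruelle's cascades and hence the Bolthausen–Sznitman coalescent [6, 25]. The induction in Proposition 3.2 is that argument. The new points are a derivation of such identities from the dynamics of a branching process, and the fact that exponential-scale estimates suffice to evaluate their coefficients.

### 1.6. Heuristics

Suppose that a site of potential $\beta\lambda$ sends emigrants to a distant site of potential $\lambda$. They arrive at times $\tau_i$ with intensity proportional to $e^{\beta\lambda\tau}$, and they found families of relative sizes $e^{-\lambda\tau_i}$. These are the jumps of a $\beta$-stable subordinator, so the families have $\mathrm{PD}(\beta,0)$ proportions. A succession of such bottlenecks should give the Bolthausen–Sznitman coalescent, with the logarithm of the potential as its clock.

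It would be hard to make this rigorous. For light tails the number of bottlenecks diverges, the good sites may be large islands, and one would need precise control of the arrivals at each of them. We argue differently.

Give the family of one particle, alive at time $s$, a little extra time. We may insert this time at the end, where the family grows at the rate $\lambda$ of typical particles at time $t$. Or we may insert it at the beginning, where it acts on the ancestor, whose potential is $\beta\lambda$ say. The two operations have the same effect. Equating them shows that $V_{n+1}$ joins a given block $I$ of $\Pi_n(s)$ with probability close to
$$\frac{|I|-\beta}{n}, \tag{1.3}$$
even conditionally on the genealogy of $V_1,\dots,V_n$. This rule characterizes the Bolthausen–Sznitman coalescent.

It remains to find the potential and the branching rate along the ancestral line of $V_1$, and only to first order. Given its position at time $s$, the ancestor is uniform among the particles at that site. So a first moment bound rules out any behaviour that is exponentially rare among those particles. For light tails this requires no information about the islands.

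### 1.7. Organization of the paper

Section 2 collects elementary estimates. Section 3 proves the Ghirlanda–Guerra identity and deduces a criterion for the Bolthausen–Sznitman genealogy, valid in any deterministic environment. Section 4 contains upper and lower bounds for unbounded potentials. Theorems 1.1, 1.2 and 1.3 are proved in Sections 5, 6 and 7, and the applications in Section 8.

### 1.8. Frequently used notation and terminology

Let $B(R)=\{z\in\mathbb Z^d:|z|\le R\}$. The position at time $s$ of the ancestor of $V_i$ is $X_i(s)$. We call the ancestral line of $V_1$ the *sampled line* and write $X=X_1$. Let $J(s)$ and $G(s)$ be its numbers of jumps and branching events up to time $s$, and put
$$A(s)=\int_0^s\xi(X(\tau))\,d\tau,\qquad D(s)=G(s)+J(s)-A(s)-2ds.$$
Thus $D$ is the number of events on the line, minus the compensator it would have on a line chosen in advance. A subscript $v$ denotes the same quantities for the ancestral line of a particle $v$. Constants $c,C>0$ may change from line to line.

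## 2. Simple estimates on random walks and branching processes

Let $p_h(y,z)$ be the transition function of the random walk, and let $k=|z-y|$. Following one shortest path gives
$$p_h(y,z)\ge e^{-2dh}h^k/k!\ge e^{-2dh}(h/k)^k. \tag{2.1}$$
The local central limit theorem gives
$$p_h(y,z)\ge ch^{-d/2}\qquad\text{if }h\ge1\text{ and }k\le\sqrt h. \tag{2.2}$$
A sum $Z$ of independent Bernoulli variables satisfies the Chernoff bound
$$P(Z\le E[Z]/2)\le e^{-E[Z]/8}. \tag{2.3}$$
Since $\operatorname{Prob}(\xi(0)>Q(R))\le R^{-d}\le\operatorname{Prob}(\xi(0)\ge Q(R))$, for $L,R>1$ we have
$$\operatorname{Prob}\Big(\max_{B(L)}\xi>Q(R)\Big)\le C(L/R)^d,\qquad \operatorname{Prob}\Big(\max_{B(L)}\xi<Q(R)\Big)\le e^{-c(L/R)^d}. \tag{2.4}$$

Under an auxiliary measure $\hat P$, let $X$ be a random walk from $0$. Given $X$, let $G$ be a Poisson process of rate $2\xi(X(s))$. Define $J$ and $A$ as before. The many-to-one lemma (see [19]) states that for any functional $f\ge0$ of the path up to time $s$,
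$$E^\xi\Big[\sum_{v\in Y(s)}f(X_v,G_v)\Big]=\hat E\big[e^{A(s)}f(X,G)\big]. \tag{2.5}$$
It gives the following control on the sampled line, uniformly in the sampling time.

**Lemma 2.1.** *For $s\le t$ and $f$ as above,*
$$E^\xi\big[N(X(s),s)f(X,G)\big]\le\hat E\big[e^{A(s)}f(X,G)\big].$$
*If $s=t$, the same holds with $N(t)$ in place of $N(X(s),s)$.*

*Proof.* Given $\mathcal F_s$, all particles at the same site are equally likely to be the ancestor of $V_1$. For $v\in Y(s)$ this probability is therefore at most $1/N(X_v(s),s)$. If $s=t$ it equals $1/N(t)$. Now apply (2.5). ∎

The next lemma moves a large group of particles from a good site to any other site.

**Lemma 2.2.** *Suppose that $\xi(y)\ge b\ge4d$ and that we start with at least $K$ particles at $y$. If*
$$E:=(b-2d)\tau-|z-y|(1+\log b)-5\ge0,$$
*then $N(z,\tau)\ge Ke^E$ with probability at least $1-2e^{-K/128}$.*

*Proof.* Let $k=|z-y|$ and $\tau'=\tau-k/b\ge0$. By [22, Lemma 2.2], each initial particle has at least $\frac12e^{(b-2d)\tau'}$ descendants at $y$ at time $\tau'$ with probability at least $1/16$. By (2.3), $N(y,\tau')\ge\frac K{64}e^{(b-2d)\tau'}$ except with probability $e^{-K/128}$.

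By (2.1), each of these particles has a descendant at $z$ at time $\tau$ with probability at least $e^{-2dk/b}b^{-k}$. The expected number of successes is at least $\frac K{64}e^{E+5}\ge2Ke^E$. Apply (2.3) again. ∎

We also need a crude estimate to get the process started. It allows the potential to have zeros.

**Lemma 2.3.** *As $t\to\infty$, $\ \mathbb P\big(N(z,t^{3/4})\ge t\text{ for all }z\in B(t^{1/3})\big)\to1$.*

*Proof.* Choose $c_0>0$ with $\operatorname{Prob}(\xi(0)\ge c_0)>0$, and let $L=\lceil\log^2t\rceil$. With probability tending to one, every site of $B(t)$ is within distance $L$ of a site where $\xi\ge c_0$. By (2.2), a particle in $B(t)$ then branches within time $L^2+1$ with probability at least $cL^{-d}$. So the probability that it stays in $B(t)$ for time $L^{d+4}$ without branching is at most $e^{-cL^2}$.

Let $g=\lceil(d+2)\log_2t\rceil$. Each binary word of length $g$ specifies a line of descent, which we continue by always choosing the first child. Each line is a random walk, and makes more than $t^{1/3}$ jumps by time $t^{1/4}$ with probability at most $e^{-t^{1/3}}$. Take a union bound over the $2^g$ lines and their first $g$ generations. With probability tending to one, at time $t^{1/4}$ these lines are $2^g$ distinct particles in $B(t^{1/3})$.

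By (2.2), each of these particles has a descendant at a given $z\in B(t^{1/3})$ at time $t^{3/4}$ with probability at least $ct^{-3d/8}$. Conclude by (2.3) and a union bound over $z$. ∎

Finally, we record that the Bolthausen–Sznitman coalescent obeys (1.3).

**Lemma 2.4.** *Regard $\Gamma_n$ as the restriction of $\Gamma_{n+1}$. Given the whole process $\Gamma_n$, the probability that $n+1$ is attached in $\Gamma_{n+1}(\beta)$ to a given block $I$ of $\Gamma_n(\beta)$ is $(|I|-\beta)/n$.*

*Proof.* We use the construction of Goldschmidt and Martin [17]. Each vertex $i\ge2$ is joined to a uniform parent in $[i-1]$ by an edge carrying an independent exponential clock of rate one. When a clock rings, the subtree beyond its edge is removed and all its labels are given to the parent. The sets of labels form the Bolthausen–Sznitman coalescent.

At time $\log(1/\beta)$, the label $n+1$ is with $I$ in exactly two cases. Either its parent is in $I\setminus\{\min I\}$, or its parent is $\min I$ and its own clock has rung. The total probability is $(|I|-1)/n+(1-\beta)/n$. ∎

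## 3. Ghirlanda–Guerra identities

In this section the potential is deterministic, and we write $P,E$ for $P^\xi,E^\xi$.

### 3.1. The forward and backward equations

**Lemma 3.1.** *Suppose that $0\le\xi\le M$. Let $\pi$ be a partition of $[n]$, let $I$ be its block containing $1$, and let $W\subseteq[0,t]$ be an interval. Let $Z$ be $\mathcal F_{\inf W}$-measurable with $|Z|\le1$. Let $F$ be a function of $(T_{ij}\wedge t)_{i<j\le n}$ with $|F|\le1$ which is $\Lambda$-Lipschitz for the supremum norm. Put*
$$\Theta(s)=\sum_{i\in I}\xi(X_i(t))-n\,\xi(X_{n+1}(t))\mathbf 1_{\{T_{1,n+1}>s\}}.$$
*Then*
$$\Big|E\Big[ZF\int_W\mathbf 1_{\{\Pi_n(s-)=\pi\}}\,dD(s)\Big]-\int_WE\big[ZF\,\mathbf 1_{\{\Pi_n(s)=\pi\}}\Theta(s)\big]ds\Big|\le|W|\Big(\Lambda+C_nM\,E\Big[\frac1{N(t)}\Big]\Big).$$

*Proof.* Fix $s$ in the interior of $W$ and a particle $v\in Y(s)$, at the site $x$ say. Condition on $\mathcal F_s$ and on the descendants of all the other particles of $Y(s)$.

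For $h\ge0$, take a family tree of duration $t-s+h$ and graft it at time $s$ in place of the descendants of $v$. The leaves of the resulting tree lie at time $t+h$ in the graft and at time $t$ elsewhere. For an $n$-tuple $\mathbf w=(w_1,\dots,w_n)$ of leaves, let $g(\mathbf w)$ be the product of $ZF$, evaluated at the splitting times of $\mathbf w$, and the indicator of the following event: $w_1$ lies in the graft, and the partition of $\mathbf w$ by ancestors just before time $s$ is $\pi$. When $g(\mathbf w)\ne0$, the entries in the graft are exactly those indexed by $I$.

Let $\varphi_h$ be the average of $g$ over all $n$-tuples of leaves. Write $E_x$ for expectation over a graft that is a BRW started from one particle at $x$, and $E_{x,x}$ when it starts with an immediate split at $x$. We compute
$$\dot\varphi_v=\lim_{h\downarrow0}h^{-1}\big(E_x[\varphi_h]-E_x[\varphi_0]\big)$$
in two ways.

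*The forward equation.* Condition on the graft up to time $t$, and let $N$ be the total number of leaves at that time. A jump after time $t$ does not change $\varphi$. Suppose instead that a leaf $w$ of the graft splits. Since $F$ sees only $T_{ij}\wedge t$, the new value is
$$(N+1)^{-n}\sum_{\mathbf w}2^{m(w)}g(\mathbf w),$$
where the sum is over the old tuples and $m(w)$ is the number of entries of $\mathbf w$ equal to $w$. As the rates are bounded, two or more events occur in $(t,t+h]$ with unconditional probability $O(h^2)$. Hence the limit exists, and
$$\dot\varphi_v=E_x\Big[N^{-n}\sum_{\mathbf w}g(\mathbf w)\sum_{w\in\text{graft}}\xi(X_w(t))\big((1+1/N)^{-n}2^{m(w)}-1\big)\Big].$$
The inner sum is always $O(M)$. If the entries of $\mathbf w$ are distinct, it equals
$$\sum_{i\in I}\xi(X_{w_i}(t))-\frac nN\sum_{w\in\text{graft}}\xi(X_w(t))+O(M/N).$$
The proportion of tuples with a repeated entry is at most $n^2/N$. We sum over $v$, remove the conditioning, and read the average over $w$ as the choice of $V_{n+1}$. This gives
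$$E\Big[\sum_{v\in Y(s)}\dot\varphi_v\Big]=E\big[ZF\mathbf 1_{\{\Pi_n(s)=\pi\}}\Theta(s)\big]+O\big(M\,E[1/N(t)]\big). \tag{3.1}$$

*The backward equation.* Contract the first $h$ units of time in the graft to a single instant. This preserves the leaves and moves each splitting time by at most $h$. It therefore changes $\varphi$ by at most $\Lambda hp_v$, where $p_v$ is the proportion of leaves that lie in the graft.

The contracted graft has duration $t-s$. Up to $O(h^2)$ in total variation, it starts from each neighbour of $x$ with probability $h$, with an immediate split with probability $\xi(x)h$, and from one particle at $x$ otherwise. Thus
$$|\dot\varphi_v-b_v|\le\Lambda E_x[p_v],\qquad b_v:=\sum_{y\sim x}E_y[\varphi_0]+\xi(x)E_{x,x}[\varphi_0]-(2d+\xi(x))E_x[\varphi_0]. \tag{3.2}$$
After summing over $v$ and taking expectations, the error is at most $\Lambda$, because the proportions $N_v(t)/N(t)$ sum to one.

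The process $G+J$ increases by one exactly when the ancestor of $V_1$ jumps or splits. Suppose that $v$ jumps to $y$ at time $s$. By the strong Markov property, the conditional expected contribution of this event to $ZF\int_W\mathbf 1_{\{\Pi_n(s-)=\pi\}}d(G+J)$ is $E_y[\varphi_0]$, averaged over the descendants of the other particles. For a split it is $E_{x,x}[\varphi_0]$, averaged in the same way. These events occur at rates $1$ and $\xi(x)$. So by the compensation formula the first two terms of $b_v$ account for $d(G+J)$. The last term accounts for $-(2d+\xi(X(s)))\,ds$. That is,
$$\int_WE\Big[\sum_{v\in Y(s)}b_v\Big]ds=E\Big[ZF\int_W\mathbf 1_{\{\Pi_n(s-)=\pi\}}\,dD(s)\Big].$$
Together with (3.1) and (3.2), this proves the lemma. ∎

### 3.2. A criterion for the Bolthausen–Sznitman genealogy

The next result reduces the genealogy to a law of large numbers along one line.

**Proposition 3.2.** *Consider a potential for which the BRW does not explode. Let $K\ge1$, $\lambda\ge2d$, $\delta\in(0,1)$ and $0<\beta_1\le\dots\le\beta_m=1$. Let $W_j=[s_j-w_j,s_j+w_j]$, $j\le m$, be disjoint subintervals of $[0,t]$, in increasing order, with $s_j\le Kw_j$ and $\lambda w_j\ge1/\delta$. Suppose that with probability at least $1-\delta$ the following all hold:*

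*(a) no particle visits a site with $\xi>K\lambda$ by time $t$, and $N(t)\ge1/\delta$;*

*(b) $\xi(X(t))\le(1+\delta)\lambda$;*

*(c) $|D(s')-D(s)-\beta_j\lambda(s'-s)|\le\delta\lambda w_j$ for all $j$ and all $s,s'\in W_j$.*

*Then the expected total variation distance between the law of $(\Pi_n(s_j))_{j\le m}$ given $\mathcal F_{s_1}$ and the law of $(\Gamma_n(\beta_j))_{j\le m}$ is at most $C\sqrt\delta$, where $C$ depends only on $n$, $m$ and $K$.*

*Proof.* It suffices to show that
$$E\big[Z\mathbf 1_{\{\Pi_n(s_j)=\pi_j\ \forall j\}}\big]=E[Z]\,P\big(\Gamma_n(\beta_j)=\pi_j\ \forall j\big)+O(\sqrt\delta) \tag{3.3}$$
for all partitions $\pi_j$, uniformly over functionals $Z$ of the history up to time $s_1$ with $|Z|\le1$. The processes in the potentials $\xi$ and $\xi\wedge K\lambda$ can be coupled so that they agree on (a). We may therefore assume that $\xi\le K\lambda$.

*Step 1: the integral against $D$.* By (2.5),
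$$E[e^{G(s)+J(s)}]\le\hat E[e^{(2e-1)A(s)+J(s)}]\le e^{7K\lambda s}.$$
So the total variation of $D$ on $W_j$ has $L^2$-norm $O(\lambda w_j)$. For any $\pi$, the set of $s$ with $\Pi_n(s-)=\pi$ is an interval. We use (c) when it holds, and the Cauchy–Schwarz inequality otherwise. For either half $W$ of $W_j$, this gives
$$E\Big|\int_W\mathbf 1_{\{\Pi_n(s-)=\pi\}}\,dD(s)-\beta_j\lambda\int_W\mathbf 1_{\{\Pi_n(s)=\pi\}}\,ds\Big|=O(\sqrt\delta\,\lambda w_j). \tag{3.4}$$

*Step 2: the potential at the sampling time.* Apply Lemma 3.1 with $n=1$, $Z=F=1$ and $W$ a half of $W_m$. We have $\beta_m=1$, $\Theta(s)\le\xi(X(t))$ and $E[1/N(t)]\le2\delta$. Hence (3.4) gives $E[\xi(X(t))]\ge\lambda(1-C\sqrt\delta)$. By (b), $E[(\xi(X(t))-\lambda)_+]\le C\delta\lambda$. Therefore, for each $i$,
$$E|\xi(X_i(t))-\lambda|=O(\sqrt\delta\,\lambda). \tag{3.5}$$

*Step 3: random times.* Select any $k$ of the $2m$ halves of the intervals $W_j$. Call them $W'_1,\dots,W'_k$, in increasing order, and let $\beta'_1,\dots,\beta'_k$ be the corresponding parameters. Let $\tau_l$ be uniform on $W'_l$, independently of everything else. Let $Z$ be $\mathcal F_{\inf W'_1}$-measurable with $|Z|\le1$. We claim that
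$$E\big[Z\mathbf 1_{\{\Pi_n(\tau_l)=\pi_l\ \forall l\}}\big]=E[Z]\,P\big(\Gamma_n(\beta'_l)=\pi_l\ \forall l\big)+O(\sqrt\delta). \tag{3.6}$$

We argue by induction on $n$, the case $n=1$ being trivial. Let $\mathcal A$ be the event on the left of (3.6), where we may assume that each $\pi_{l+1}$ refines $\pi_l$. For a block $I$ of $\pi_j$, let $\mathcal A_{j,I}$ be the event that $\mathcal A$ occurs and $n+1$ is attached to $I$ in $\Pi_{n+1}(\tau_j)$. By exchangeability we may suppose that $1\in I$.

Apply Lemma 3.1 with $\pi=\pi_j$, $W=W'_j$ and
$$F=\prod_{l\ne j}\frac1{|W'_l|}\int_{W'_l}\mathbf 1_{\{\Pi_n(s)=\pi_l\}}\,ds.$$
The set $\{s<t:\Pi_n(s)=\pi_l\}$ is an interval whose endpoints are a maximum and a minimum of splitting times, truncated at $t$. So we can take $\Lambda=4m\delta\lambda$. Divide by $\lambda|W'_j|$ and use (3.4) and (3.5). We obtain
$$\beta'_jE[Z\mathbf 1_{\mathcal A}]=|I|\,E[Z\mathbf 1_{\mathcal A}]-nE[Z\mathbf 1_{\mathcal A_{j,I}}]+O(\sqrt\delta),$$
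that is,
$$E[Z\mathbf 1_{\mathcal A_{j,I}}]=\frac{|I|-\beta'_j}{n}E[Z\mathbf 1_{\mathcal A}]+O(\sqrt\delta). \tag{3.7}$$
This also holds for $j=0$ if we set $\pi_0=\{[n]\}$, $\beta'_0=0$ and $\mathcal A_{0,[n]}=\mathcal A$.

An extension of the nested partitions $(\pi_l)$ to $[n+1]$ is specified by the last level $j\ge0$ at which $n+1$ is not a singleton, and the block $I$ that it joins there. The indicator of this extension is
$$\mathbf 1_{\mathcal A_{j,I}}-\sum_{I'\in\pi_{j+1},\ I'\subseteq I}\mathbf 1_{\mathcal A_{j+1,I'}},$$
where the sum is empty if $j=k$. By Lemma 2.4, the Bolthausen–Sznitman coalescent satisfies (3.7) exactly, with $Z=1$. So (3.6) for $n$ implies (3.6) for $n+1$.

*Step 4: fixed times.* Apply (3.6) with $Z=1$ to the two halves of $W_j$. They have the same parameter, so the partitions at the two random times agree with probability $1-O(\sqrt\delta)$. By monotonicity, they then agree with $\Pi_n(s_j)$. Now (3.3) follows from (3.6) applied to the $m$ right halves. ∎

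## 4. Upper and lower bounds

In this section the potential is unbounded.

### 4.1. Upper bounds along lines of descent

Fix a time $s$ and write $a=a(s)$ and $r=r(s)$, so that $r\log a=as$. The *score* of a line of descent at time $\tau\le s$ is
$$\Psi(\tau)=A(\tau)-J(\tau)\log a.$$
It approximates the logarithm of the expected number of particles that behave like that line.

**Lemma 4.1.** *Fix $R,\varepsilon>0$. There is $c>0$ such that for every $\eta>0$ the following statements hold with $P^\xi$-probability tending to one as $s\to\infty$, uniformly over $t\ge s$ and over potentials with $\max_{B(Rr)}\xi\le Ra/2$.*

*(i) Every $v\in Y(s)$ has $J_v(s)<Rr$, and $\Psi_v(\tau)\ge-\eta as$ for all $\tau\le s$.*

*(ii) Let $\mathcal B$ be the event that $\sup_{\tau\le s}|D(\tau)-A(\tau)|>\varepsilon as$. Then*
$$\log N(X(s),s)\le\Psi(s)+\eta as-cas\mathbf 1_{\mathcal B}.$$
*If $t=s$, the same bound holds for $\log N(t)$.*

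*Proof.* Let $b=a/\log a$. By (2.5) and the branching property,
$$\sum_{v\in Y(\tau)}e^{-A_v(\tau)}\,b^{J_v(\tau)}\,e^{-2d(b-1)\tau}$$
is a martingale of mean one. By Doob's inequality, with probability at least $1-1/s$ all lines satisfy
$$A_v(\tau)-J_v(\tau)\log b\ge-2dbs-\log s=-o(as)\qquad\text{for all }\tau\le s. \tag{4.1}$$
Suppose that a line made its $\lfloor Rr\rfloor$th jump at a time $\tau\le s$. Until then it would have stayed in $B(Rr)$, so $A_v(\tau)\le Ras/2$. But $\lfloor Rr\rfloor\log b\sim Ras$, which contradicts (4.1). Hence $J_v(s)<Rr$. Since $Rr(\log a-\log b)=o(as)$, (i) follows.

For (ii), let $\mathcal B'$ be the event that $\sup_{\tau\le s}|G(\tau)-2A(\tau)|>\varepsilon as/2$. On $\{J(s)<Rr\}$ we have $|D-A|\le|G-2A|+o(as)$, so $\mathcal B$ implies $\mathcal B'$ for large $s$.

Under $\hat P$, given a path $X$ with $J(s)<Rr$, the process $G$ is a unit Poisson process run with the clock $2A\le Ras$. The exponential maximal inequality gives $\hat P(\mathcal B'\mid X)\le2e^{-cas}$ for some $c=c(R,\varepsilon)>0$. Apply Lemma 2.1 to
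$$f=e^{-A(s)}\,b^{J(s)}\exp(cas\mathbf 1_{\mathcal B'})\,\mathbf 1_{\{J(s)<Rr\}}.$$
We get $E^\xi[N(X(s),s)f]\le3\hat E[b^{J(s)}]=e^{o(as)}$, and likewise for $N(t)$ when $t=s$. Markov's inequality and (i) finish the proof. ∎

### 4.2. Particles find good sites quickly

Now write $a=a(t)$ and $r=r(t)$.

**Lemma 4.2.** *There are $\gamma\in(\kappa,1)$ and $C>0$ such that for every $\varepsilon>0$ the following statements hold with $\mathbb P$-probability tending to one, as first $t\to\infty$ and then $\rho\downarrow0$.*

*(i) Some route in $B(\rho r)$ of duration at most $C\rho^{1-\gamma}$ ends at a site where $\xi_t\ge\rho^\gamma$. Moreover, every site $z$ is the endpoint of a route of duration at most $C\rho^{1-\gamma}+\rho^{-\gamma}|z|/r$ whose earlier sites lie in $B(\rho r)$.*

*(ii) $N(z,\varepsilon t)\ge t$ for all $z\in B(\rho r)$.*

*Proof.* Fix $\gamma\in(\kappa,1)$. Choose $\eta>0$ so small that $(\kappa+\eta)(1+\eta)<\gamma$ and $r^\eta\le t^{1/13}$ for large $t$. Let $x_j=2^{-j}\rho$, and let $k$ be the first index with $x_kr\le t^{1/3}$. For $j\le k$, let $z_j$ maximize $\xi$ over $B(x_jr)$. By (2.4),
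$$\xi(z_j)\ge Q(x_j^{1+\eta}r)\qquad\text{for all }j\le k,$$
except with probability $\sum_{j\ge0}\exp(-cx_j^{-\eta d})$, which tends to zero with $\rho$.

We have $x_j^{1+\eta}r\ge t^{1/4}$. So Potter's bound [3, Theorem 1.5.6] gives $Q(x_j^{1+\eta}r)\ge\frac12x_j^{(1+\eta)(\kappa+\eta)}Q(r)$ for large $t$. For small $\rho$ and large $t$, it follows that
$$\xi(z_j)\ge b_j:=(ax_j^\gamma)\vee4d\qquad\text{for all }j\le k.$$
The route $0,z_k,z_{k-1},\dots,z_0$ has duration at most $t^{1/3}a/r+\sum_j3x_j^{1-\gamma}\le C\rho^{1-\gamma}$. Appending $z$ adds at most $\rho^{-\gamma}(\rho+|z|/r)$. This proves (i).

By Lemma 2.3, with high probability $z_k$ holds at least $t$ particles at time $t^{3/4}$. By Lemma 2.2, $t$ particles at $z_j$ produce at least $t$ particles at a given site within distance $3x_jr$, after any given time exceeding
$$\frac{3x_jr(1+\log a)+5}{b_j-2d}\le Cx_j^{1-\gamma}t.$$
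Each such step fails with probability at most $2e^{-t/128}$. We pass from $z_k$ to $z_{k-1}$, and so on to $z_0$, and use all the time remaining until $\varepsilon t$ to pass from $z_0$ to $z$. This is possible once $C\rho^{1-\gamma}<\varepsilon/2$. A union bound over the steps and over $z$ proves (ii). ∎

## 5. Light tails

Throughout this section the potential has light tails.

**Proposition 5.1.** *For every $\varepsilon>0$,*
$$\lim_{s\to\infty}\ \sup_{t\ge s}\ \mathbb P\Big(\sup_{\tau\le s}|D(\tau)-a(s)\tau|>2\varepsilon a(s)s\Big)=0.$$

*Proof.* Write $a=a(s)$ and $r=r(s)$. As $Q$ is slowly varying, (2.4) shows that for every fixed $x>0$,
$$a^{-1}\max_{B(xr)}\xi\to1\quad\text{in probability.} \tag{5.1}$$
Take $c$ from Lemma 4.1 with $R=4$, and fix $\eta>0$ with $6\eta<c\wedge\varepsilon\wedge1$. The statements below hold with probability tending to one as $s\to\infty$ and then $\rho\downarrow0$, uniformly in $t\ge s$. We assume that $\rho\le\eta$.

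By (5.1), $\xi\le(1+\eta)a$ on $B(4r)$, and some $y\in B(\rho r)$ has $\xi(y)\ge(1-\eta)a$. By Lemma 4.2, $N(y,\eta s)\ge s$. Apply Lemma 2.2 with $b=(1-\eta)a$ and $\tau=(1-\eta)s$, and take a union bound. This gives
$$\log_+N(z,s)\ge(1-4\eta)as-|z|\log a\qquad\text{for all }z\in B(4r).$$
The sampled line stays in $B(4r)$ by Lemma 4.1(i). We take $z=X(s)$, note that $|X(s)|\le J(s)$, and compare with Lemma 4.1(ii). We find that
$$(1-5\eta)as+cas\mathbf 1_{\mathcal B}\le A(s)\le(1+\eta)as.$$
Thus $\mathcal B$ does not occur. Moreover, the nondecreasing function $(1+\eta)a\tau-A(\tau)$ stays between $0$ and $6\eta as$ on $[0,s]$. So both $|D(\tau)-A(\tau)|$ and $|A(\tau)-a\tau|$ are at most $\varepsilon as$ there. ∎

*Proof of Theorem 1.1.* Set $s_{m+1}=t/2$ and $\beta_{m+1}=1$. We apply Proposition 3.2 with $\lambda=a(t)$, $K=2$, $w_j=s_j/2$ and a fixed $\delta$. Since $a$ is slowly varying and unbounded, $s_1\to\infty$ and $s_j/s_{j+1}\to0$. So the intervals $W_j$ satisfy the hypotheses for large $t$.

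Conditions (a) and (b) hold with $\mathbb P$-probability tending to one, by Lemma 2.3, (5.1) and Lemma 4.1(i) with $s=t$. So does (c), by Proposition 5.1 with $s=2s_j$, because $a(2s_j)\sim\beta_j\lambda$. Hence the set of potentials satisfying the hypothesis of Proposition 3.2 has probability tending to one. As $\delta$ is arbitrary, the first assertion follows.

The second follows because $a(T_{12})\le\beta_1a(t)$ exactly when $1$ and $2$ are separated in $\Pi_2(s_1)$. ∎

## 6. Heavy tails

Throughout this section the potential has heavy tails, $a=a(t)$ and $r=r(t)$. The optimal route is $y_0,\dots,y_k$, with arrival times $h_0,\dots,h_k$. Regular variation gives
$$r^d\operatorname{Prob}(\xi_t(0)>x)\to x^{-\alpha}\qquad\text{for all }x>0. \tag{6.1}$$

### 6.1. First properties of the optimal route

Given $R,\nu>0$, a *pad* is a site of $B(Rr)$ where $\xi_t>\nu$. A *list* is a nonempty sequence $\mathbf z=(z_1,\dots,z_l)$ of distinct pads. Let $h_1(\mathbf z)$ be the infimum of the durations of routes to $z_1$ whose earlier sites lie in $B(Rr)$ and are not pads. Set
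$$h_{i+1}(\mathbf z)=h_i(\mathbf z)+\frac{|z_{i+1}-z_i|}{r\,\xi_t(z_i)},\qquad\Phi(\mathbf z)=\xi_t(z_l)\big(1-h_l(\mathbf z)\big).$$
Then $\Phi(\mathbf z)\le\Phi^*$.

**Lemma 6.1.** *Fix $0<\sigma_1<\dots<\sigma_m<1$ and $\varepsilon>0$. There are $R,\nu,g>0$ such that for all large $t$, the event $\mathcal E_t$ that the following all hold has probability at least $1-\varepsilon$.*

*(E1) $\xi_t\le R/2$ on $B(Rr)$, and the optimal route lies in $B(Rr)$.*

*(E2) $\Phi^*\ge3\nu/2$, the origin is not a pad, and the optimal route reaches a pad by time $\sigma_1/2$.*

*(E3) The number $\nu$ and the values of $\xi_t$ at the pads differ pairwise by at least $g$.*

*(E4) If two lists consist of different sets of pads and both have value at least $\nu$, then their values differ by at least $g$.*

*(E5) $|h_i-\sigma_j|\ge g$ for all $i$ and $j$.*

On $\mathcal E_t$, the pads of the optimal route form a list $\mathbf z^*$. By optimality, $\Phi(\mathbf z^*)=\Phi^*$, and the $h_i(\mathbf z^*)$ are the arrival times of the optimal route at these pads. This uses only (E1) and (E2).

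*Proof.* Take $\gamma$ from Lemma 4.2. We have $Q(R^{1/\gamma}r)\sim R^{\kappa/\gamma}a$. So for large $R$, (2.4) shows that the first part of (E1) fails with probability at most $CR^{d(1-1/\gamma)}$. When it holds, any route leaving $B(Rr)$ has duration at least $2$, and so is not optimal. Fix such an $R$.

Take $\rho$ small and put $\nu=\rho^\gamma/2$. On the event of Lemma 4.2(i), $\Phi^*\ge\rho^\gamma(1-C\rho^{1-\gamma})\ge3\nu/2$. So the optimal route contains a pad. If it first reaches one at the site $z$ and time $h$, then $|z|/r\le\nu h$. Optimality and Lemma 4.2(i) give $h\le C\rho^{1-\gamma}+h/2$, whence $h\le\sigma_1/2$ for small $\rho$. The origin is a pad with probability tending to zero. This gives (E2). Fix such a $\nu$.

By (6.1), we can choose $k_0$ and $\rho'>0$ so that, with probability as close to one as we wish, there are at most $k_0$ pads and any two are at distance at least $\rho'r$. Condition on such a set of pads and on the potential elsewhere. This fixes all the $h_1(\mathbf z)$. The values of $\xi_t$ at the pads are now i.i.d., and by (6.1) their law converges weakly to a Pareto law. So each lies in any given interval of length $x$ with probability at most $Cx+o(1)$, uniformly over intervals. This gives (E3) for small $g$.

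For (E4), suppose that a pad $z$ belongs to $\mathbf z$ but not to $\mathbf z'$. Fix the values at the other pads in $(\nu,R/2]$, and let $\xi_t(z)$ vary in that interval. Then $\Phi(\mathbf z')$ is constant. If $z$ is not the last entry of $\mathbf z$, then $\Phi(\mathbf z)$ has derivative at least $4\nu\rho'/R^2$. If it is the last entry, then $\Phi(\mathbf z)$ is linear, and it can reach $\nu$ only if its slope is at least $2\nu/R$. In both cases, (E4) fails for this pair only when $\xi_t(z)$ lies in an interval of length $O(g)$. The number of pairs is bounded.

Similarly, for $i\ge2$ the derivative of $h_i(\mathbf z)$ in $\xi_t(z_{i-1})$ is at most $-4\rho'/R^2$. This gives (E5) for the arrival times after the first pad. The others are at most $\sigma_1/2$. ∎

### 6.2. There are not too few particles

**Lemma 6.2.** *For every $\eta>0$, $\ \mathbb P\big(\log N(t)\ge(\Phi^*-\eta)at\big)\to1$.*

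*Proof.* At the cost of an arbitrarily small probability, we may assume that (E1) holds for some fixed $R$. By Lemma 4.2, we may also assume that $N(z,\eta t/R)\ge t$ for all $z\in B(\rho r)$, for some fixed $\rho\le\eta$. There is nothing to prove unless $\Phi^*>\eta$, and then $1-h_k>2\eta/R$.

Let $y_i$ be the first site of the optimal route with $\xi_t(y_i)>\rho$. Then $|y_i|\le\rho h_ir\le\rho r$, so $y_i$ holds $t$ particles at time $\eta t/R$. For $j\ge i$, apply Lemma 2.2 with $b=\xi(y_j)\in[\rho a,Ra]$. It takes $t$ particles at $y_j$ to $t$ particles at $y_{j+1}$ in time $(1+o(1))(h_{j+1}-h_j)t$, uniformly in $j$. There are at most $\#B(Rr)$ steps, so all succeed with probability tending to one.

Thus $y_k$ holds $t$ particles at a time no later than $(h_k+\eta/R+o(1))t$. A last application of Lemma 2.2, with $z=y=y_k$, gives $\log N(t)\ge(\Phi^*-\eta/2-o(1))at$. ∎

### 6.3. The sampled line follows the optimal route

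In the next statement and its proof, $o(1)$ denotes a quantity whose product with $\mathbf 1_{\mathcal E_t}$ tends to zero in $\mathbb P$-probability. We discard events whose probability tends to zero.

**Proposition 6.3.** *Let $\lambda=\xi(y_k)$. On $\mathcal E_t$ we have $\xi(X(t))\le\lambda$ and*
$$\sup_{\sigma_1/2\le\sigma\le\sigma'\le1}\Big|\frac{D(\sigma't)-D(\sigma t)}{\lambda t}-\int_\sigma^{\sigma'}\beta_t(x)\,dx\Big|=o(1).$$

*Proof.* We use Lemma 4.1 with $s=t$, and Lemma 6.2. The sampled line stays in $B(Rr)$. Moreover, if $\eta=\eta(t)>0$ tends to zero slowly enough, the function $\psi(\sigma)=\eta+\Psi(\sigma t)/(at)$ satisfies
$$\psi\ge0\ \text{ on }[0,1],\qquad\psi(1)\ge\Phi^*.$$
Define
$$\zeta(\sigma)=\sqrt\eta\vee\max_{\tau\le\sigma t}\xi_t(X(\tau)),\qquad H(\sigma)=\sigma-\frac{\psi(\sigma)}{\zeta(\sigma)}.$$
Then $-\sqrt\eta\le H(0)\le0$. At each jump of the line, $\psi$ decreases by $1/r$. Therefore
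$$H(\sigma)-H(0)=L_1(\sigma)+L_2(\sigma)+L_3(\sigma), \tag{6.2}$$
where
$$L_1(\sigma)=\int_0^\sigma\Big(1-\frac{\xi(X(xt))}{a\zeta(x)}\Big)dx,\quad L_2(\sigma)=\sum_{x\le\sigma}\frac1{r\zeta(x-)},\quad L_3(\sigma)=\sum_{x\le\sigma}\psi(x)\Big(\frac1{\zeta(x-)}-\frac1{\zeta(x)}\Big),$$
and the sums run over the rescaled jump times. All three functions are nondecreasing. They measure the time lost by sitting at inferior sites, by travelling, and by reaching a new record later than necessary.

Since $3\nu/2\le\psi(1)\le\eta+\zeta(1)$, the line visits a pad. Let $\mathbf z=(z_1,\dots,z_l)$ list the pads at which $\zeta$ increases, and let $\tau_1<\dots<\tau_l$ be the rescaled times at which they are reached. Put $\Delta_i=L_2(\tau_i)-h_i(\mathbf z)$. Between $\tau_i$ and $\tau_{i+1}$ the line makes at least $|z_{i+1}-z_i|$ jumps, so $\Delta_1\le\dots\le\Delta_l$.

We claim that $\Delta_1\ge-o(1)$. Let $y$ be the first site on the line with $\xi_t(y)>\sqrt\eta$. Each jump up to the arrival at $y$ adds $1/(r\sqrt\eta)$ to $L_2$, and $L_2(1)\le2$ by (6.2). Hence $|y|\le2\sqrt\eta\,r$. By Lemma 4.2(i) and (6.1), with probability tending to one as $t\to\infty$ and then $\rho\downarrow0$, the ball $B(\rho r)$ contains no pad and contains a route to $y$ of duration at most $C\rho^{1-\gamma}$. Extend this route through the successive record sites of the line from $y$ to $z_1$. This adds at most $L_2(\tau_1)$ to its duration, which proves the claim.

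Now evaluate (6.2) at $\sigma=1$, where $\zeta(1)=\xi_t(z_l)\in[\nu,R/2]$. We get
$$\Phi^*\le\psi(1)\le\Phi(\mathbf z)-\xi_t(z_l)\big(L_1(1)+L_3(1)+\Delta_l\big)+o(1).$$
As $\Phi(\mathbf z)\le\Phi^*$, it follows that
$$\Phi(\mathbf z)=\Phi^*+o(1),\qquad\psi(1)=\Phi^*+o(1),\qquad L_1(1)+L_3(1)+\max_i|\Delta_i|=o(1). \tag{6.3}$$
By (E4), $\mathbf z$ and $\mathbf z^*$ consist of the same pads. Both are ordered by potential, so $\mathbf z=\mathbf z^*$. In particular, $\xi(X(t))\le a\zeta(1)=\lambda$.

By (E3), $1/\zeta(\tau_i-)-1/\zeta(\tau_i)\ge4g/R^2$. So the bound on $L_3$ gives $\max_i\psi(\tau_i)=o(1)$. Then (6.2) and (6.3) give
$$\tau_i=H(\tau_i)+o(1)=h_i(\mathbf z^*)+o(1),$$
uniformly in $i$. Hence $\int_{\sigma_1/2}^1|a\zeta(x)/\lambda-\beta_t(x)|\,dx=o(1)$. Together with $L_1(1)=o(1)$, this proves the proposition with $A$ in place of $D$.

Finally, fix $\varepsilon>0$ in Lemma 4.1(ii). With Lemma 6.2 it gives $\Phi^*\le\psi(1)-c\mathbf 1_{\mathcal B}+o(1)$. By (6.3), $\mathcal B$ does not occur. So $\sup_{\tau\le t}|D(\tau)-A(\tau)|/(at)=o(1)$. ∎

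*Proof of Theorem 1.2.* Fix $\varepsilon>0$ and work on the event $\mathcal E_t$ of Lemma 6.1. There $\nu a\le\lambda\le Ra/2$ and $1-h_k\ge3\nu/R$. By this and (E5), there is a deterministic $w>0$ with the following property. Setting $\sigma_{m+1}=1-w$, the intervals $[\sigma_j-w,\sigma_j+w]$, $j\le m+1$, are disjoint subsets of $[\sigma_1/2,1]$, the function $\beta_t$ is constant on each, and it equals $1$ on the last.

Apply Proposition 3.2 with $s_j=\sigma_jt$, $w_j=wt$, $\beta_j=\beta_t(\sigma_j)$ and $K=\max(R/\nu,1/w)$. For fixed $\delta$, the probability that $\mathcal E_t$ occurs and one of (a)–(c) fails tends to zero. This follows from Lemmas 2.3 and 4.1(i) and Proposition 6.3. Let $\delta\downarrow0$ and then $\varepsilon\downarrow0$. ∎

## 7. Bounded potentials

In this section $M=\operatorname{ess\,sup}\xi(0)\in(0,\infty)$. Write $u_y(z,s)$ for the expected number of particles at $z$ at time $s$ when we start from $y$, so that $u=u_0$. Then
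$$u_y(z,s+s')\ge u_y(x,s)\,u_x(z,s'),\qquad p_s(y,z)\le u_y(z,s)\le e^{Ms}. \tag{7.1}$$
Almost surely there are arbitrarily large boxes on which $\xi$ is arbitrarily close to $M$. Restricting the walk in (2.5) to go to such a box, stay there and return, we obtain the standard fact
$$s^{-1}\log u(0,s)\to M\qquad\text{almost surely.} \tag{7.2}$$

### 7.1. There are not too few particles

**Lemma 7.1.** *For all $R,\eta>0$, as $s\to\infty$,*
$$\mathbb P\big(\log_+N(z,s)\ge\log u(z,s)-\eta s\ \text{ for all }z\in B(Rs)\big)\to1.$$

*Proof.* Fix a small $\varepsilon>0$. The constants in $O(\cdot)$ depend only on $d$, $M$ and $R$. By comparison with a Yule process, the number of descendants of a particle after time $h$ has second moment at most $2e^{2Mh}$. So, by Chebyshev's inequality, $K$ particles at $y$ produce at least $Ku_y(z,h)/2$ particles at $z$ after time $h$, except with probability
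$$\frac{8e^{2Mh}}{K\,u_y(z,h)^2}. \tag{7.3}$$

We first build up a population at the origin. Given $\varepsilon'>0$, use (7.2) to choose $L$ with $\operatorname{Prob}(u(0,L)\ge4)\ge1-\varepsilon'$. By Lemma 2.3, $N(0,s^{3/4})\ge s$ with high probability. If $u(0,L)\ge4$, then by (7.3) this lower bound doubles every $L$ units of time, with total failure probability at most $Ce^{2ML}/s$. So there are $c>0$ and a deterministic $s_0\le\varepsilon s$ such that $N(0,s_0)\ge e^{cs}$ with probability at least $1-\varepsilon'-o(1)$.

Let $\mathcal V$ be a finite set of nonzero rational vectors that is $\varepsilon$-dense in $\{w\in\mathbb R^d:|w|\le R\}$ and contained in it. Let $q$ be a common denominator. By (7.1) and Kingman's subadditive ergodic theorem, for $w\in\mathcal V$ the quantity $n^{-1}\log u(nw,n)$ converges almost surely along multiples of $q$ to a constant $\chi(w)\le M$.

For an integer $k$, let $n$ be the least multiple of $q$ with $kn\ge(1+2\varepsilon)s$. Fix $k$ so large that $n\le\varepsilon s$ and $2Mn\le cs/2$ for large $s$. By stationarity, with probability tending to one,
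$$u(knw,kn)\le e^{kn(\chi(w)+\varepsilon)},\qquad u_{jnw}((j+1)nw,n)\ge2e^{n(\chi(w)-\varepsilon)}$$
for all $w\in\mathcal V$ and $0\le j<k$.

Given $z\in B(Rs)$, choose $w\in\mathcal V$ with $|z-knw|\le\varepsilon kn\le kn-s$. By (7.1) and (2.1),
$$\log u(z,s)\le\log u(knw,kn)+2d(kn-s)\le s\chi(w)_++O(\varepsilon s). \tag{7.4}$$
It now suffices to show that $\log_+N(z,s)\ge s\chi(w)-O(\varepsilon s)$. We may assume that $\chi(w)\ge\varepsilon$.

Choose $j$ with $(1-3\varepsilon)s\le jn\le(1-2\varepsilon)s$. Apply (7.3) $j$ times with $h=n$. Each application fails with probability at most $2e^{-cs/2}$. So with high probability, for all such $w$, there are at least $e^{jn(\chi(w)-\varepsilon)}$ particles at $jnw$ at time $s_0+jn$.

The remaining time is between $\varepsilon s$ and $3\varepsilon s$, and $|z-jnw|=O(\varepsilon s)$. By (2.1), the expected number of these particles with a descendant at $z$ at time $s$ is at least $e^{s\chi(w)-O(\varepsilon s)}$. If this bound is less than $e^{\varepsilon s}$, the desired inequality is trivial. Otherwise it follows from (2.3), simultaneously for all $z$. Finally take $\varepsilon$ small in terms of $\eta$, and let $\varepsilon'\downarrow0$. ∎

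### 7.2. Proof of Theorem 1.3

We bound $D$ from below by comparing the process with a slowed-down copy of itself.

**Proposition 7.2.** *For every $\varepsilon>0$, $\ \sup_{t\ge s}P^\xi\big(D(s)<(M-\varepsilon)s\big)\to0$ in probability as $s\to\infty$.*

*Proof.* Let $R=M+4d$. By (2.5), the expected number of particles outside $B(Rs)$ at time $s$ is at most $e^{(M-R)s}\hat E[e^{J(s)}]\to0$.

Fix a small $\delta>0$, put $\theta=e^{-\delta}$, and let
$$f=\theta^{G(s)+J(s)}\,e^{(1-\theta)(A(s)+2ds)}.$$
We have $\hat E[\theta^{G(s)}\mid X]=e^{2(\theta-1)A(s)}$. Also, $\theta^{J(s)}e^{(1-\theta)2ds}$ is the density of the walk slowed down by the factor $\theta$. Hence
$$\hat E\big[e^{A(s)}f\,\mathbf 1_{\{X(s)=z\}}\big]=u(z,\theta s).$$
Lemma 2.1 therefore gives
$$E^\xi\Big[\frac{N(X(s),s)\,f}{u(X(s),\theta s)}\mathbf 1_{\{X(s)\in B(Rs)\}}\Big]\le\#B(Rs).$$
Since $\log f\ge-\delta D(s)-C\delta^2s$, Markov's inequality shows that
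$$\delta D(s)\ge\log N(X(s),s)-\log u(X(s),\theta s)-C\delta^2s$$
with $P^\xi$-probability tending to one, uniformly in $t$ and $\xi$.

On the other hand, Lemma 7.1, (7.1) and (7.2) give an event that does not involve $t$, and has $\mathbb P$-probability tending to one, on which
$$\log_+N(z,s)\ge\log u(z,\theta s)+\log u(0,(1-\theta)s)-\delta^2s\ge\log u(z,\theta s)+\delta Ms-C\delta^2s$$
for all $z\in B(Rs)$. Combining the two bounds gives $D(s)\ge(M-C\delta)s$. ∎

*Proof of Theorem 1.3.* Apply Lemma 3.1 with $n=1$, $Z=F=1$ and $W=[0,s]$. By symmetry, for $\tau\le s$,
$$E^\xi[\Theta(\tau)]=E^\xi\big[\xi(X_2(t))\mathbf 1_{\{T_{12}\le\tau\}}\big]\le M\,P^\xi(T_{12}\le s).$$
Since $N(t)\ge N(s)$, we obtain
$$P^\xi(T_{12}\le s)\ge\frac{E^\xi[D(s)]}{Ms}-C\,E^\xi\Big[\frac1{N(s)}\Big].$$
Now $D(s)\ge-(M+2d)s$. So Proposition 7.2 and Lemma 2.3 show that $\sup_{t\ge s}P^\xi(T_{12}>s)\to0$ in probability. This supremum is nonincreasing in $s$, so it also converges almost surely. ∎

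## 8. Proofs of Theorems 1.4 and 1.5

Given $\mathcal F_s$, the family sizes $N_v(t)$ are independent. We show that their proportions then determine the law of their sum, up to scale. Let $S_\beta$ have Laplace transform $e^{-\theta^\beta}$, so that $S_1=1$.

**Lemma 8.1.** *Consider a sequence of finite families $(N_v)$ of independent positive random variables, with sums $N$. In each family, sample indices independently with probabilities $N_v/N$. Suppose that for some $\beta\in(0,1]$ and every $n$, the induced partition of $[n]$ converges in law to $\Gamma_n(\beta)$. Then the ranked proportions converge to $\mathrm{PD}(\beta,0)$ in finite-dimensional distributions. Moreover $N/\mu\Rightarrow S_\beta$, where $\mu$ is defined by $E[e^{-N/\mu}]=e^{-1}$.*

*Proof.* The ranked block frequencies of the Bolthausen–Sznitman coalescent at time $\log(1/\beta)$ have law $\mathrm{PD}(\beta,0)$ [5, 26]. By Kingman's continuity theorem [26, Chapter 2], convergence of exchangeable partitions is equivalent to finite-dimensional convergence of their ranked frequencies. This is the first assertion.

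For the second, it suffices to find constants $c'$, one for each family, such that $N/c'$ converges in law to a positive multiple of $S_\beta$. Convergence of Laplace transforms then identifies the limit of $\mu/c'$. Let $N_{(k)}$ be the $k$th largest term, or zero if there is none.

Suppose first that $\beta<1$. Let $q_k$ be a median of $N_{(k)}$, and let $j=\lceil k^{2/3}\rceil$. The counts $\#\{v:N_v\ge q_k\}$ and $\#\{v:N_v>q_k\}$ are sums of independent Bernoulli variables, so their variances are at most their means. The first is at least $k$ with probability at least $1/2$. The second is less than $k$ with probability at least $1/2$. By Chebyshev's inequality, their means are respectively at least $k-C\sqrt k$ and at most $k+C\sqrt k$. By Chebyshev's inequality again,
$$P\big(N_{(k+j)}\le q_k\le N_{(k-j)}\big)\ge1-Ck^{-1/3}.$$
On this event, $N/(k^{1/\beta}q_k)$ lies between the two numbers $N/(k^{1/\beta}N_{(k\pm j)})$. By the first assertion, these converge in law to $(e_{k\pm j}/k)^{1/\beta}\sum_ie_i^{-1/\beta}$. As $k\to\infty$, both limits tend almost surely to $\sum_ie_i^{-1/\beta}$, which is distributed as a multiple of $S_\beta$. We may therefore take $c'=k^{1/\beta}q_k$, with $k$ growing slowly enough along the sequence.

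Now let $\beta=1$, so that $N_{(1)}/N\to0$ in probability. Let $q$ be a median of $N$, and fix $\varepsilon\in(0,1/4)$. Then $P(N_{(1)}\le\varepsilon q)\ge1/2-o(1)$. By independence, the number $K$ of terms exceeding $\varepsilon q$ eventually has mean at most one.

Let $N'$ be the sum of the other terms. We have $\operatorname{Var}N'\le\varepsilon qE[N']$ and $P(N'\le q)\ge1/2$, which imply $E[N']\le2q$. On $\{K\ge1\}$ we have $N/N_{(1)}\le K+N'/(\varepsilon q)$, and the right side is tight. Hence $P(K\ge1)\to0$. So $N=N'$ with high probability, and $\operatorname{Var}N'\le2\varepsilon q^2$. As $\varepsilon$ is arbitrary, $N/q\to1$ in probability. ∎

*Proof of Theorem 1.4.* The conclusion of Proposition 3.2 is conditional on $\mathcal F_{s_1}$. So the proofs of Theorems 1.1 and 1.2 show that, for each $n$, the total variation distance between the law of $\Pi_n(s)$ given $(\xi,\mathcal F_s)$ and the law of $\Gamma_n(\beta)$ tends to zero in $\mathbb P$-probability. For heavy tails, $\beta\ge2\nu/R$ on the event of Lemma 6.1.

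The laws of $\Gamma_n(\beta)$, $\mathrm{PD}(\beta,0)$ and $S_\beta$ are continuous in $\beta\in(0,1]$. By compactness, Lemma 8.1 therefore holds uniformly for $\beta$ bounded away from zero: its conclusions hold to any prescribed accuracy once the above distance is small enough for a large enough $n$. Apply this to the conditionally independent variables $N_v(t)$, $v\in Y(s)$. ∎

*Proof of Theorem 1.5.* (i) We have $E[\exp(-(xS_\beta^\beta)^{1/\beta})]=e^{-x}$. So as $\beta\downarrow0$, $S_\beta^{-\beta}$ converges in law to an exponential variable. Consequently
$$\sup_{c>0}P(c\le S_\beta\le Kc)\to0\qquad\text{as }\beta\downarrow0.$$
For $\beta<1$ the law of $S_\beta$ has no atoms, so Theorem 1.4(ii) gives uniform convergence of the conditional distribution functions. Conditioning on $\mathcal F_s$, we see that it suffices to make $\beta$ small with high probability.

For light tails, $\beta$ is ours to choose. For heavy tails, on (E1) the optimal route stays in $B(\sigma Rr/2)$ up to time $\sigma$. By (6.1), the maximum of $\xi_t$ on this ball tends to zero in probability as $t\to\infty$ and then $\sigma\downarrow0$. Meanwhile $\xi_t(y_k)\ge\Phi^*$ is bounded away from zero in probability, by Lemma 4.2(i). So $\beta_t(\sigma)$ is small with high probability when $\sigma$ is small. This proves the first assertion.

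The second follows from Markov's inequality, since
$$P^\xi\big(N(t)\ge U(t)/K\big)\le1/K+\sup_{c>0}P^\xi\big(c\le N(t)\le K^2c\big).$$

(ii) We use an argument in the style of Dekking and Host [11]. Fix $\varepsilon\in(0,1/8)$ and an integer $k$ with $(1-\varepsilon)^k\le\varepsilon$. By Lemma 2.3, for almost every $\xi$ there is $h$ with $P^\xi(N(0,h)\ge k)\ge1-\varepsilon$.

Given $t$, let $y$ be the largest integer with $P^\xi(N(t)\ge y)\ge\varepsilon$. The branching property at time $h$ gives $P^\xi(N(t+h)\ge y)\ge1-2\varepsilon$. Since $E^\xi[N(t+h)\mid\mathcal F_t]\le e^{Mh}N(t)$, Markov's inequality then gives $P^\xi(N(t)\ge\varepsilon e^{-Mh}y)\ge1-3\varepsilon$. Hence
$$P^\xi\big(\varepsilon e^{-Mh}y\le N(t)\le y\big)\ge1-4\varepsilon.$$
This interval contains every median of $N(t)$, and $h$ does not depend on $t$. ∎

## Glossary of notation

| Notation | Definition/description |
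|---|---|
| $Q(R)$, $\kappa$ | Upper $R^{-d}$-quantile of the potential, and its index |
| $a(t)$, $r(t)$ | Scales of potential and space; $r\log a=ta$ |
| $N(t)$, $N(z,t)$ | Numbers of particles |
| $U(t)$, $u(z,t)$ | Their expectations given $\xi$ |
| $V_i$, $X_i(s)$ | Sampled particles and the positions of their ancestors |
| $\Pi_n(s)$, $T_{ij}$ | Ancestral partition and splitting times |
| $\Gamma_n(\beta)$ | Bolthausen–Sznitman coalescent at time $\log(1/\beta)$ |
| $J$, $G$, $A$ | Jumps, branching events and integrated potential along a line |
| $D(s)$ | $G(s)+J(s)-A(s)-2ds$ |
| $\Psi$ | The score $A-J\log a$ |
| $\xi_t$ | $(\xi\vee1)/a(t)$ |
| $\Phi^*$, $h_j$, $\beta_t$ | Value, arrival times and clock of the optimal route |
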